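\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\E{{\mathbb E}}
\def\F{{\mathcal F}}
\def\W{{\mathcal W}}
\def\LL{{\mathcal L}}
\def\GG{{\mathcal G}}
\def\SO{\operatorname{SO}}
\def\GL{\operatorname{GL}}
\def\USp{\operatorname{USp}}
\def\Sym{\operatorname{Sym}}
\def\Ad{\operatorname{Ad}}
\def\tr{\operatorname{tr}}
\def\pr{\operatorname{pr}}
\def\sgn{\operatorname{sgn}}
\def\rk{\operatorname{rk}}
\def\RE{\operatorname{Re}}
\def\IM{\operatorname{Im}}
\def\Pl{{\rm Pl}}
\def\<{\langle}
\def\>{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\begin{document}
\title[Analytic Rank One]{Antisymmetric Paramodular Forms of Analytic Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}

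\begin{abstract}
In each weight $k\ge3$, a positive proportion of the antisymmetric paramodular newforms of large prime level have analytic rank exactly one. In weight~$3$ these are the canonical forms on moduli spaces of polarized Kummer surfaces. More generally, for paramodular forms on $\SO(2n+1)$, with any $n$ and any regular weight, at least $7/8$ of the odd forms have analytic rank one and at least $1/2$ of the even forms have analytic rank zero, asymptotically and with harmonic weights. No hypothesis on the zeros of $L$-functions is used.
\end{abstract}

\maketitle

\section{Introduction}

This article shows that the antisymmetry of a paramodular newform is often the only reason for its $L$-function to vanish at the center.

A newform $f\in S_k(K(p))$ with Fricke eigenvalue $\epsilon$ has root number $(-1)^k\epsilon$, and $f$ is called {\it antisymmetric\/} when this sign is $-1$. Gritsenko, Poor and Yuen \cite{GPY} constructed antisymmetric forms of weights $2$ and $3$ as Borcherds products. They were guided by the elliptic curve of conductor $37$ and rank one, and by its analogue of conductor $587$ in the Paramodular Conjecture \cite{BK}. Their forms of weight $3$ are canonical forms on the moduli space $K(p)^+\backslash{\mathcal H}_2$ of polarized Kummer surfaces \cite{GH}. The existence of antisymmetric forms is now much better understood. Many abelian surfaces are known to be modular \cite{BCGP}, and for $k\ge3$ Ibukiyama \cite{Ib} has computed the dimensions of both Fricke eigenspaces, which are of order $p^2$.

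We study the analytic ranks of these forms. The root number gives only the parity of the rank, and the standard expectation is the following.
\smallskip

\noindent{\bf Minimalist Conjecture.}
{\it As $p\to\infty$, almost all symmetric newforms in $S_k(K(p))$, for fixed $k\ge3$, have analytic rank zero, and almost all antisymmetric newforms have analytic rank one.}
\smallskip

For elliptic newforms of prime level, the first results in this direction are due to Duke \cite{Du}. Positive proportions were obtained by VanderKam \cite{Va}, Kowalski and Michel \cite{KM}, and Iwaniec and Sarnak \cite{IS}. This work led to the proportions $1/2$ for even forms and $7/8$ for odd forms, see \cite{KMV}. In degree two, moments of spinor $L$-functions have been computed from Kitaoka's formula, with applications to nonvanishing, by Blomer \cite{Bl1} and Waibel \cite{Wai}; see also \cite{BD}. Second moments have been bounded by means of the Kuznetsov formula in \cite{Man} and \cite{CLM}. For nonvanishing on $\GL(3)$ in the level aspect see \cite{WW}. To our knowledge, none of these works produces simple central zeros of spinor $L$-functions.

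Our main result has two versions. The first, Theorem~\ref{mr1}, concerns Gross's paramodular groups \cite{Gr} in $\SO(2n+1)$, where the $L$-functions have degree $2n$. The case $n=1$ is that of $\Gamma_0(p)$, and the case $n=2$ is that of $K(p)$. We prove that {\it the proportions $1/2$ and $7/8$ hold, with harmonic weights, for every $n$ and every regular weight.} The second version, Theorem~\ref{mr2}, counts forms of degree two without weights: {\it for each $k\ge3$ and all large primes $p$, at least $c_kp^2$ antisymmetric newforms in $S_k(K(p))$ have analytic rank one, and at least $c_kp^2$ symmetric nonlift newforms have analytic rank zero, where $c_k>0$.} We do not prove the full conjecture, and our method does not reach weight~$2$.

Section~3 proves an asymptotic Petersson formula whose range is as long as the classical one. We estimate no Kloosterman sums, because in this range none occur. Blomer \cite{Bl2} used the absence of Kloosterman terms in this way on $\GL(n)$; compare \cite{Man} and \cite{As} in degree two. Here we also isolate a single discrete series and separate the two root numbers. Section~4 applies the mollifier method of \cite{KMV}. Sections~5 and~6 remove the harmonic weights. The usual way to do this relies on the automorphy of the adjoint lift. We avoid it by computing the first moment a second time, on definite quinary lattices. The final section gives consequences.

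\section{Background}

Fix $n\ge1$ and $\kappa_1>\dots>\kappa_n>0$ in $\frac12+\Z$. The level $p$ is a large prime, and $q$ denotes a prime. Implied constants may depend on $n$, $\kappa$ and other fixed data, but never on $p$.

Let $V$ be the rational quadratic space with
$$
Q\Big(\sum_{i=1}^n x_ie_i+zv+\sum_{i=1}^n y_if_i\Big)=z^2+\sum_{i=1}^n x_iy_i ,
$$
and put $(x,y)=Q(x+y)-Q(x)-Q(y)$. Let $G=\SO(V)$, let $T$ be the diagonal torus, and let $TU$ be the Borel subgroup fixing the flag defined by $e_1,\dots,e_n$, with modulus character $\delta_B$. Let $\psi$ be the standard unramified generic character of $U(\Q)\backslash U(\A)$. Haar measures are fixed independently of $p$, and $U(\Q)\backslash U(\A)$ has volume one.

The form $Q/p$ is integral on the lattice spanned by the $e_i$, $pv$ and the $pf_i$. Let $J$ be the stabilizer of this lattice in $G(\Q_p)$. It acts by $\pm1$ on the $p$-part of the discriminant group, which is generated by $v$. The kernel $K_p$ is the {\it paramodular group.\/} The other coset contains the Atkin--Lehner involution $\iota$, which exchanges $e_1$ and $pf_1$, negates $v$, and fixes the other basis vectors. Since $TU$ fixes $v$ modulo the $e_i$, we have
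\begin{equation}\label{borel}
TU(\Q_p)\cap J\subseteq K_p .
\end{equation}
Put $K=K_p\prod_{q\ne p}G(\Z_q)$, and let $m_p$ be the volume of $U(\A_f)\backslash U(\A_f)K$.

Write $W_\phi$ for the $\psi$-Whittaker function of an automorphic form $\phi$. The {\it generic spectrum\/} is the orthogonal complement, in the discrete spectrum of $G$, of the forms with $W_\phi=0$. It is multiplicity free and consists of cusp forms, see \cite[\S3]{LM}. We collect the facts about it that we need.

\begin{thm}\label{facts}
Let $\pi$ be an irreducible constituent of the generic spectrum.
\begin{enumerate}
\item {\rm(\cite{CKPS}, \cite{GRS}, \cite{JS})} There is a transfer $\Pi$ of $\pi$ to $\GL(2n)$, compatible with Langlands parameters at all places. It is an isobaric sum of distinct unitary cuspidal representations of symplectic type.
\item {\rm(\cite{LRS}, \cite{MS})} Each irreducible summand of the parameter of $\pi_\infty$ is the twist of a unitary one by $|\cdot|^s$, with $s$ real and $|s|\le\frac12-\frac1{4n^2+1}$.
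\item {\rm(\cite{Ca})} If $\pi_\infty$ is a discrete series, then $\Pi$ is tempered at every prime.
\item {\rm(\cite[Theorem 1]{Ch}; \cite{RS} for $n=2$)} If $\pi_p$ is ramified and $\pi_p^{K_p}\ne0$, then $\pi_p$ has conductor $p$, the space $\pi_p^{K_p}$ is a line, and $\iota$ acts on it by the local root number. If $\pi_p$ is tempered, the Whittaker functional is nonzero on this line.
\end{enumerate}
\end{thm}

Let $\pi_\kappa$ be the generic discrete series of $G(\R)$ with infinitesimal character $\kappa$. For $g=uak$ in Iwasawa coordinates, let $y_1(g),\dots,y_n(g)$ be the values of the simple roots on $a$. There is an $\eta_0>0$ such that the Whittaker function of each smooth vector of $\pi_\kappa$ satisfies
\begin{equation}\label{decay}
W(g)\ll\delta_B(a)^{1/2}\prod_i\min(y_i,y_i^{-1})^{\eta_0},
\end{equation}
see \cite[\S15.2]{Wal}. These functions therefore span a dense subspace of a copy $\W$ of $\pi_\kappa$ in $L^2(U(\R)\backslash G(\R),\psi)$.

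Consider the $\pi$ in the generic spectrum with $\pi_\infty\cong\pi_\kappa$ and $\pi^K\ne0$. Those unramified at $p$ are called {\it old;\/} they form a finite set independent of $p$. The others form our family $\F_p$.

\begin{df}
For $\pi$ old or in $\F_p$, the harmonic weight $h_\pi$ is $m_p$ times the squared operator norm of the map $\pi^K\to\W$, $\phi\mapsto W_\phi|_{G(\R)}$. For a subset of $\F_p$, we write $h\{\cdots\}$ for the sum of its weights.
\end{df}

Thus $h_\pi=m_p\|W_\phi|_{G(\R)}\|^2/\|\phi\|^2$ for $\pi\in\F_p$ and any nonzero $\phi\in\pi^K$. For $n=1$ this is the usual inverse Petersson norm. We put $L(s,\pi)=L(s,\Pi)$, omitting the gamma factor and placing the center at $s=\frac12$. We write $\sgn(\pi)$ for the root number and $\rk(\pi)$ for the order of vanishing at the center.
\smallskip

By Theorem~\ref{facts}(3), the Satake parameters of $\pi$ define a conjugacy class $(x_q)$ in $X=\prod_{q\ne p}\USp(2n)$. A class function $\alpha$ on $X$ thus has a value $\alpha(\pi)$. Let $\E$ denote the mean for Haar measure on $X$, and put $\|\alpha\|^2=\E|\alpha|^2$. The irreducible characters $\Theta_a$ of $X$ are real. They are indexed by tuples $a=(a_1,\dots,a_n)$ of positive integers prime to $p$ with $a_{i+1}\mid a_i$, the highest weight at $q$ being $(\operatorname{ord}_qa_i)_i$. Put $|a|=a_1\cdots a_n$.

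\begin{df}
A class function has length $Y$ if it is a linear combination of the $\Theta_a$ with $|a|\le Y$. A Dirichlet polynomial of length $Y\le p^2$ is a sum $\sum_{m\le Y}c_mm^{-1/2}$ over $m$ prime to $p$, where $\sup_X|c_m|\le p^{o(1)}$ and $c_m$ is a linear combination of those $\Theta_a$ for which $m/|a|$ is the square of an integer.
\end{df}

Both classes are closed under products, and lengths multiply. We have $\E[c_m\bar c_{m'}]=0$ unless $mm'$ is a square, so a Dirichlet polynomial has norm at most $p^{o(1)}$. The basic examples of coefficients $c_m$ are $\lambda_m$ and $\mu_m$, where
$$
\sum_m\frac{\lambda_m}{m^{s}}=\prod_{q\ne p}\det(1-x_qq^{-s})^{-1},\qquad
\sum_m\frac{\mu_m}{m^{s}}=\prod_{q\ne p}\det(1-x_qq^{-s}).
$$

\section{Poincar\'e Series and Orthogonality}

\begin{thm}\label{orth}
For each $\delta>0$ there are $\eta,C>0$ with the following property. Let $\alpha$ and $\beta$ have lengths $Y$ and $Y'\le p^{1-\delta}$. If $YY'\le p^{2-\delta}$, then
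$$
\sum_{\pi\in\F_p}h_\pi\,\alpha(\pi)\overline{\beta(\pi)}
=\E[\alpha\bar\beta]+O\big(p^{-\eta}(1+Y/p)^C\|\alpha\|\|\beta\|\big).
$$
If $YY'\le p^{1-\delta}$, then
$$
\sum_{\pi\in\F_p}h_\pi\sgn(\pi)\,\alpha(\pi)\overline{\beta(\pi)}\ll p^{-\eta}\|\alpha\|\|\beta\|.
$$
\end{thm}

Let $F$ be a bounded measurable function on $G(\R)$ that transforms on the left by $\psi$ and has compact support modulo $U(\R)$. Let $t(a)\in T(\A_f)$ multiply $e_i$ by $a_i$. For a finite sum $\alpha=\sum\alpha_a\Theta_a$ put
$$
\Phi_\alpha(u\,t(a)k)=\psi(u)\,\delta_B(t(a))^{1/2}\alpha_a\qquad(u\in U(\A_f),\ k\in K),
$$
and let $\Phi_\alpha$ vanish elsewhere on $G(\A_f)$. This is well defined because $\psi$ is trivial on $U(\A_f)\cap t(a)Kt(a)^{-1}$. The Poincar\'e series
$$
P_{F,\alpha}(g)=\sum_{\gamma\in U(\Q)\backslash G(\Q)}(F\otimes\Phi_\alpha)(\gamma g)
$$
is a locally finite sum, with compact support on $G(\Q)\backslash G(\A)$.

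For $1\le j\le n$ put $\Delta_j(g)=\det\big((ge_b,e_c)\big)_{b,c\le j}$. These functions are invariant under $U$ on both sides, and they vanish at $g=1$.

\begin{lm}\label{geom}
Let $F$ and $F'$ be supported in $U(\R)\Omega$ and $U(\R)\Omega'$, and suppose that $|\Delta_j|\le D$ on $\Omega\Omega'^{-1}$ for all $j$. Let $\alpha$ and $\beta$ have lengths $Y$ and $Y'$. Then
\begin{alignat*}{2}
\<P_{F,\alpha},P_{F',\beta}\>&=m_p\<F,F'\>\,\E[\alpha\bar\beta]&\qquad&\text{if } DYY'<p^2,\\
\<P_{F,\alpha},\iota P_{F',\beta}\>&=0&&\text{if } DYY'<p,
\end{alignat*}
where $\iota\in J$ acts by right translation.
\end{lm}

\begin{proof}
Unfolding writes each inner product as a sum over $U(\Q)\backslash G(\Q)/U(\Q)$. Choose representatives $\gamma$ that normalize $T$. The term of $\gamma$ vanishes unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $(U\cap\gamma^{-1}U\gamma)(\A)$. This forces every simple root with positive image under $\gamma$ to have simple image. As is standard, the Weyl element of $\gamma$ is then the product of the longest elements of $G$ and of a standard Levi subgroup
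$$
\GL(n_1)\times\dots\times\GL(n_b)\times\SO(2n-2j+1),\qquad j=n_1+\dots+n_b.
$$
If $j=0$, the condition on $\psi$ gives $\gamma=1$. This term is the asserted main term of the first inner product. By \eqref{borel} it does not contribute to the second.

Suppose that a term with $j\ge1$ is nonzero. The element $\gamma$ maps the span of $e_1,\dots,e_j$ to that of $f_1,\dots,f_j$, so $\Delta_j(\gamma)\ne0$. The real place gives $|\Delta_j(\gamma)|\le D$. At the primes $q\ne p$ we have $\gamma\in U\,t(a)\,G(\Z_q)\,t(a')^{-1}U$ with $|a|\le Y$ and $|a'|\le Y'$, so $|a||a'|\Delta_j(\gamma)\in\Z_q$. At $p$ we have $\gamma\in UJU$, so $\Delta_j(\gamma)\in p^j\Z_p$. Hence $DYY'\ge p^j$. This proves the second formula, and leaves only $j=1$ in the first.

In that case $\gamma\in\iota T$ and $\gamma\in UK_pU$. It suffices to show that $\Delta_1(k)\in p^2\Z_p$ for every $k\in K_p\cap U\iota TU$. Let $P_1$ be the stabilizer of the line through $e_1$, with unipotent radical $N_1$. If $\Delta_1(k)/p$ is a unit, then the coefficient of $pf_1$ in the isotropic vector $ke_1$ is a unit. An Eichler transformation $u\in N_1\cap J$ therefore takes $ke_1$ to a multiple of $f_1$, and $\iota uk\in P_1\cap J$. Now $U\iota TU=N_1\iota TU$, and factorization in $N_1\iota P_1$ is unique. Hence $\iota uk\in TU\cap J$. By \eqref{borel}, both $u$ and $\iota uk$ lie in $K_p$. So does $k$, and we obtain the contradiction $\iota\in K_p$.
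\end{proof}

For a fixed $F$ and $\alpha$ of any length $Y$, the lemma implies
\begin{equation}\label{crude}
\|P_{F,\alpha}\|\ll m_p^{1/2}(1+Y/p)^C\|\alpha\|.
\end{equation}
Indeed, cut $F$ into $O(\varrho^{-\dim G})$ pieces supported in sets $U(\R)\Omega$ with $\Omega$ of diameter $\varrho$. For each piece we may take $D\ll\varrho$, because $\Delta_j(1)=0$. If $\varrho$ is a small multiple of $(1+Y/p)^{-2}$, the lemma computes the norm of each piece, and \eqref{crude} follows from the triangle inequality.

\begin{lm}\label{gap}
There is a neighborhood ${\mathcal O}$ of $\kappa$ in the space of infinitesimal characters, independent of $p$, with the following property. The part of any $P_{F,\alpha}$ with infinitesimal character in ${\mathcal O}$ lies in the sum of the old $\pi$ and the $\pi\in\F_p$.
\end{lm}

\begin{proof}
Let ${\mathcal O}$ consist of the Weyl orbits of those $\nu$ with $|\nu_i-\kappa_i|<1/(8n^2+2)$ for all $i$. The $2n$ numbers $\pm\nu_i$ are then close to distinct elements of $\frac12+\Z$.

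The continuous spectrum is induced from unitary representations of proper Levi subgroups, each of which has a factor $\GL(b)$. The entries of the infinitesimal character of a unitary representation of $\GL_b(\R)$ are permuted by $x\mapsto-\bar x$. A fixed entry is purely imaginary. A pair of exchanged entries gives two of the numbers $\pm\nu_i$ with the same real part. Neither occurs in ${\mathcal O}$.

The discrete part of $P_{F,\alpha}$ lies in the generic spectrum. Let $\pi$ be a constituent with infinitesimal character in ${\mathcal O}$. By Theorem~\ref{facts}(2), the parameter of $\pi_\infty$ has no summand of dimension one. A summand of dimension two contributes entries $s\pm b/2$, with $b$ a positive integer. Here $s$ is close to an element of $\frac12\Z$, which must be $0$ by the same bound. So $b$ is odd. If $s\ne0$, the dual summand gives two further entries close to $\pm b/2$, which is impossible. Thus $\pi_\infty$ has the parameter of $\pi_\kappa$. Being generic, it is $\pi_\kappa$.
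\end{proof}

\begin{proof}[Proof of Theorem~\ref{orth}]
Fix a smooth unit vector $W\in\W$, and fix $F$ with $\<F,W\>=1$. Let $\xi$ be a smooth function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put
$$
F'=W\prod_i\xi\Big(\frac{\log y_i}{\delta'\log p}\Big).
$$
For large $p$ we have $\<F,F'\>=1$. If $\delta'$ is small in terms of $\delta$, we may take $D<p^\delta$ for both pairs $(F,F')$ and $(F',F')$. Left invariant derivatives of the $\log y_i$ are bounded. So by \eqref{decay} there is an $\eta>0$ such that $F'-W$ and each of its left invariant derivatives have norm $O(p^{-\eta})$. We allow $\eta$ to decrease below.

Let $z_1,\dots,z_n$ generate the center of the enveloping algebra and annihilate $\pi_\kappa$. The map $\nu\mapsto(z_i(\nu))_i$ is proper and vanishes only on the orbit of $\kappa$. Hence $\sum|z_i(\nu)|^2\gg1$ outside ${\mathcal O}$. The part of $P_{F',\beta}$ outside ${\mathcal O}$ therefore has squared norm
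\begin{equation}\label{outside}
\ll\sum_i\|P_{z_iF',\beta}\|^2=m_p\|\beta\|^2\sum_i\|z_iF'\|^2\ll m_p\,p^{-2\eta}\|\beta\|^2,
\end{equation}
where the equality is Lemma~\ref{geom}.

Now let $\pi$ be old or in $\F_p$, and let $\phi\in\pi^K$. Unfolding and the Casselman--Shalika formula give $\<P_{F,\alpha},\phi\>=m_p\,\alpha(\pi)\<F,W_\phi|_{G(\R)}\>$. Summing over an orthonormal basis, we find that $\pi$ contributes
\begin{equation}\label{contribution}
m_p\,h_\pi\,\alpha(\pi)\overline{\beta(\pi)}\,\<\pr_\W F,F'\>
\end{equation}
to $\<P_{F,\alpha},P_{F',\beta}\>$. The last factor is $1+O(p^{-\eta})$ and does not depend on $\pi$. Inserting $\iota$ multiplies \eqref{contribution} by the local root number if $\pi\in\F_p$, and by a number of modulus at most $1$ if $\pi$ is old. The local root number equals $\sgn(\pi)$ up to a sign depending only on $\kappa$.

It remains to discard the finitely many old $\pi$. Bessel's inequality and \eqref{crude} give
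\begin{equation}\label{bessel}
h_\pi^{1/2}|\alpha(\pi)|\ll(1+Y/p)^C\|\alpha\|
\end{equation}
for every $\alpha$. Apply this to $\sum_m\lambda_m(\pi)\lambda_m$, summed over squarefree $m<p$. The pole of $L(s,\Pi\times\Pi)$ shows that $\sum_m\lambda_m(\pi)^2\gg p$, so $h_\pi\ll1/p$. Temperedness and Cauchy's inequality give $|\beta(\pi)|\le p^{o(1)}Y'^{1/2}\|\beta\|$. Hence $h_\pi^{1/2}|\beta(\pi)|\ll p^{-\delta/3}\|\beta\|$, and by \eqref{bessel} the old $\pi$ belong to the error term.

Both formulas now follow by comparing Lemma~\ref{geom} with the sum of the terms \eqref{contribution}. By Lemma~\ref{gap}, the rest of the spectrum is bounded by means of \eqref{crude} and \eqref{outside}.
\end{proof}

\section{First Version of Main Result}

We allow a fixed quadratic twist, since it requires no extra work.

\begin{thm}\label{mr1}
Fix $n$, $\kappa$, and a real primitive Dirichlet character $\chi$, possibly trivial. As $p\to\infty$ we have
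$$
h\{\sgn(\pi\otimes\chi)=\pm1\}=\tfrac12+o(1),\qquad h\{\Pi\text{ is not cuspidal}\}=o(1),
$$
where the first formula holds for each sign, and
$$
h\{\rk(\pi\otimes\chi)=0\}\ge\tfrac14-o(1),\qquad
h\{\rk(\pi\otimes\chi)=1\}\ge\tfrac7{16}-o(1).
$$
\end{thm}

Let $d$ be the conductor of $\chi$, let $\ell=\frac12\log p$, and let $r\in\{0,1\}$. Put
$$
\GG(s)=p^{s/2}\Big(\frac d{2\pi}\Big)^{ns}\prod_{i=1}^n\frac{\Gamma(\frac12+\kappa_i+s)}{\Gamma(\frac12+\kappa_i)},
\qquad \Lambda(s)=\GG(s)L(\tfrac12+s,\pi\otimes\chi).
$$
The function $\Lambda$ is entire, decays rapidly in vertical strips, and satisfies $\Lambda(s)=\sgn(\pi\otimes\chi)\Lambda(-s)$. The ratio $\sgn(\pi\otimes\chi)/\sgn(\pi)=\chi(p)\chi(-1)^n$ is constant on $\F_p$. Moving contours gives
\begin{align*}
\Lambda^{(r)}(0)&=\big(1+(-1)^r\sgn(\pi\otimes\chi)\big)\,\frac1{2\pi i}\int_{(2)}\Lambda(s)\frac{ds}{s^{r+1}},\\
\Lambda^{(r)}(0)^2&=\frac2{2\pi i}\int_{(2)}\Lambda^{(r)}(s)^2\frac{ds}s .
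\end{align*}
The second formula does not involve the root number. This matters because the signed part of Theorem~\ref{orth} has the shorter range.

Expand the $L$-functions in Dirichlet series, and fix a small $\varepsilon>0$. Terms of index above $p^{1/2+\varepsilon}$ in the first integral, or above $p^{1+\varepsilon}$ in the second, contribute less than any power of $1/p$. By temperedness, the remaining terms of index divisible by $p$ in the second integral contribute $O(p^{-1/3})$. What is left defines real Dirichlet polynomials $A_r$ and $B_r$, of lengths $p^{1/2+\varepsilon}$ and $p^{1+\varepsilon}$, with
\begin{equation}\label{afe}
\begin{aligned}
\Lambda^{(r)}(0)&=\big(1+(-1)^r\sgn(\pi\otimes\chi)\big)A_r(\pi)+O(p^{-10}),\\
\Lambda^{(r)}(0)^2&=B_r(\pi)+O(p^{-1/3}).
\end{aligned}
\end{equation}

Fix $0<\theta<1$ and a smooth real function $f$ with compact support in $(-\infty,\theta]$. Our mollifier is
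$$
M=\sum_m\frac{\chi(m)\mu_m}{\sqrt m}\,f\Big(\frac{\log m}\ell\Big),
$$
a Dirichlet polynomial of length $p^{\theta/2}$. Put
$$
I_r=-\int_0^\infty(1+x)^rf'(x)\,dx,\qquad H=\int_0^\infty f'(x)^2\,dx .
$$
For use in section~6, let $\E_\Pl$ denote the mean on $X$ for the product of the spherical Plancherel measures. By Macdonald's formula, the factor at $q$ is invariant under $x_q\mapsto-x_q$ and has density $1+O(1/q)$ with respect to Haar measure.

\begin{lm}\label{main}
As $p\to\infty$, both $\ell^{-r}\E[A_rM]$ and $\ell^{-r}\E_\Pl[A_rM]$ tend to $\frac12I_r$, and
$$
\ell^{-2r}\,\E[B_rM^2]\to\frac12\Big(I_r^2+\frac H{2r+1}\Big).
$$
\end{lm}

\begin{proof}
We treat $f$ by Fourier analysis, as is done for sieve weights in \cite[Appendix D]{GT}. Write $f(x)=\int_\R\varphi(t)e^{-wx}\,dt$, where $w=1+it$ and $\varphi$ is a Schwartz function. Put $D_q(s)=\det(1-x_qq^{-1/2-s})$ and
$$
Z_1(s;u)=\prod_{q\nmid pd}\E\,\frac{D_q(u)}{D_q(s)},\qquad
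Z_2(s_1,s_2;u_1,u_2)=\prod_{q\nmid pd}\E\,\frac{D_q(u_1)D_q(u_2)}{D_q(s_1)D_q(s_2)}.
$$
Terms of odd degree in $x_q$ have mean zero. The corresponding Dirichlet series therefore converge absolutely when all variables have positive real part, and the signs $\chi(q)$ play no role. Restoring the negligible tails, and writing $u_j=w_j/\ell$, we have up to $o(1)$
\begin{align*}
\E[A_rM]&=\int\varphi(t)\,\frac1{2\pi i}\int_{(1/\ell)}\GG(s)Z_1(s;w/\ell)\frac{ds}{s^{r+1}}\,dt,\\
\E[B_rM^2]&=\iint\varphi(t_1)\varphi(t_2)\,\frac2{2\pi i}\int_{(1/\ell)}
\partial_{s_1}^r\partial_{s_2}^r\big[\GG(s_1)\GG(s_2)Z_2\big]_{s_1=s_2=s}\frac{ds}s\,dt_1dt_2 .
\end{align*}
On $\USp(2n)$ the functions $(\tr x)^2$ and $\tr\wedge^2x$ have mean $1$, and $\tr\Sym^2x$ has mean $0$. Hence
\begin{align*}
Z_1&=\frac{\zeta(1+2u)}{\zeta(1+s+u)}\,R_1,\\
Z_2&=\frac{\zeta(1+s_1+s_2)\zeta(1+u_1+u_2)\zeta(1+2u_1)\zeta(1+2u_2)}{\prod_{i,j}\zeta(1+s_i+u_j)}\,R_2,
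\end{align*}
where $R_1$ and $R_2$ are holomorphic and bounded, uniformly in $p$, when all real parts exceed $-1/8$. Since $Z_1(s;s)=Z_2(s_1,s_2;s_1,s_2)=1$, both $R_1$ and $R_2$ equal $1$ at the origin. Replacing $\E$ by $\E_\Pl$ changes the three means by $O(1/q)$, so all these statements remain true.

On $\RE s=1/\ell$ the inner integrals are $O(\ell^{O(1)})$. We may thus restrict to $|t|,|t_j|\le\sqrt\ell$. Move the part $|\IM s|\le\ell$ of the contour to $\RE s=-c/\log\ell$, staying within the classical zero-free region of $\zeta$. There $\GG(s)\ll e^{\ell\RE s-|\IM s|}$, and the zeta factors are $O(\ell^{O(1)})$. So the new contour contributes $o(1)$. The only pole crossed is $s=0$.

Compute its residue on the circle $s=z/\ell$, $|z|=\frac12$, using Cauchy's formula for the derivatives. With a relative error of $O(\ell^{-1/2})$ in each factor, we may replace $\GG(z/\ell)$ by $e^z$, $\zeta(1+x/\ell)$ by $\ell/x$, and $R_1,R_2$ by $1$. After division by $\ell^r$, the first residue becomes the coefficient of $z^r$ in $e^z(z+w)/2w$, which is $\frac12(1+1/w)^r$.

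For the second residue put $P=w_1w_2$, $S=w_1+w_2$ and
$$
g(z)=e^z(z+w_1)(z+w_2)=\sum g_jz^j,
$$
so that $g_0=P$, $g_1=P+S$, $g_2=\frac12P+S+1$ and $g_3=\frac16P+\frac12S+1$. After division by $\ell^{2r}$, we need the constant term in $z$ of
$$
\frac1{2PS}\,\partial_{z_1}^r\partial_{z_2}^r\Big[\frac{g(z_1)g(z_2)}{z_1+z_2}\Big]_{z_1=z_2=z}.
$$
This is $g_0g_1/2PS$ for $r=0$ and $(g_1g_2-g_0g_3)/2PS$ for $r=1$. In both cases it equals
$$
\frac12\Big(1+\frac1{w_1}\Big)^r\Big(1+\frac1{w_2}\Big)^r+\frac1{2(2r+1)}\,\frac{w_1w_2}{w_1+w_2}.
$$
The lemma follows from $\int\varphi(t)(1+1/w)^rdt=I_r$ and $\iint\varphi(t_1)\varphi(t_2)\frac{w_1w_2}{w_1+w_2}\,dt_1dt_2=H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mr1}]
The first assertion is Theorem~\ref{orth} with $\alpha=\beta=1$. If $\Pi$ is not cuspidal, then one of its summands has conductor $1$. Only finitely many such summands are compatible with $\kappa$. So $x_2$ has an eigenvalue in a fixed finite set, and lies in a fixed closed set of Haar measure zero. Theorem~\ref{orth} shows that $x_2$ becomes equidistributed. This gives the second assertion.

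Take $\delta=(1-\theta)/4$, and take $\varepsilon$ small in terms of $\delta$, $\eta$ and $C$. Apply both formulas of Theorem~\ref{orth} to $(A_r,M)$, and the first formula to $(B_r,M^2)$ and $(M,M)$. By \eqref{afe} and Lemma~\ref{main},
\begin{align}
\ell^{-r}\sum_{\pi\in\F_p} h_\pi\Lambda^{(r)}(0)M(\pi)&\to\tfrac12I_r,\notag\\
\ell^{-2r}\sum_{\pi\in\F_p} h_\pi\Lambda^{(r)}(0)^2M(\pi)^2&\to\tfrac12\Big(I_r^2+\frac H{2r+1}\Big).\label{second}
\end{align}
The function $\Lambda$ is even or odd, so $\Lambda^{(r)}(0)\ne0$ exactly when the analytic rank is $r$. Cauchy's inequality gives
$$
h\{\rk(\pi\otimes\chi)=r\}\ge\frac12\Big(1+\frac H{(2r+1)I_r^2}\Big)^{-1}-o(1).
$$
Finally let $\theta\to1$, and let $-f'$ tend to $(1+x)^r$ in $L^2[0,1]$. Then $I_r$ and $H$ both tend to $(2^{2r+1}-1)/(2r+1)$, and the lower bound tends to $\frac12(1-2^{-2r-1})$.
\end{proof}

\section{Isometries of Quinary Lattices}

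In this section and the next, $n=2$ and $\kappa=(k-\frac32,\frac12)$ with $k\ge3$. Under $\operatorname{PGSp}(4)\cong\SO(5)$, the nonlift newforms in $S_k(K(p))$, taken up to scalars, correspond bijectively to the $\pi\in\F_p$ with $\Pi$ cuspidal. The spinor $L$-function of the newform is $L(s,\pi)$. This is Schmidt's description \cite{Sch1}, \cite{Sch2}, which rests on Arthur's classification.

Theorem~\ref{mr1} alone does not count newforms, since the weights might be concentrated on few of them. We therefore compute a first moment with weights that are bounded by $1$.

Consider the genus of positive definite even lattices $\LL$ of rank $5$ and determinant $2p$. Its mass $\sum_{[\LL]}|\SO(\LL)|^{-1}$ is of order $p^2$. Let $G'$ be the special orthogonal group of $\LL\otimes\Q$; it is split at each $q\ne p$. Let $\rho$ be the representation of $G'(\R)$ on harmonic polynomials of degree $k-3$. Let $\vartheta^+$ be the trivial character of $\SO(\LL\otimes\hat\Z)$, and let $\vartheta^-$ be its action on the $p$-part of $\LL^\vee/\LL$. The space ${\mathcal M}^\pm$ of algebraic modular forms consists of the functions on $G'(\A_f)$ with
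$$
\phi(\gamma xu)=\vartheta^\pm(u)\rho(\gamma)\phi(x)\qquad\big(\gamma\in G'(\Q),\ u\in\SO(\LL\otimes\hat\Z)\big).
$$
Its norm is given by $\|\phi\|^2=\sum_{[\LL]}|\SO(\LL)|^{-1}|\phi(\LL)|^2$. The following was conjectured in essence by Ibukiyama. It is proved in \cite{vH} and \cite{RW}, and with signs in \cite{DPRT}; see \cite[\S3]{Ib} for the list of lifts.

\begin{thm}\label{JL}
Each space ${\mathcal M}^\pm$ has an orthonormal basis of Hecke eigenforms, consisting of
\begin{enumerate}
\item one form for each nonlift newform in $S_k(K(p))$ with Fricke eigenvalue $\mp1$, having the same Satake parameters at all $q\ne p$;
\item $O(p)$ lifts of Saito--Kurokawa or Yoshida type, whose Satake eigenvalues at $q$ have modulus at most $q^{1/2}$;
\item at most one constant function, whose Satake eigenvalues have modulus at most $q^{3/2}$.
\end{enumerate}
\end{thm}

By Siegel's formula, the mean number of vectors of norm $t<p$ in the genus is $O(t^{3/2}p^{-1/2})$. Indeed, the local densities are bounded, and are $1+O(q^{-2})$ at $q$. So there is a $c_0>0$ such that at least half of the mass consists of lattices with minimum at least $c_0p^{1/5}$. We call these lattices {\it balanced.\/} A balanced lattice has $O(R^5p^{-1/2})$ nonzero vectors of Euclidean length at most $R$.

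Call an isometry $\sigma$ of $\LL\otimes\Q$ {\it stable\/} if it preserves $\LL\otimes\Z_p$ and acts trivially on the $p$-part of $\LL^\vee/\LL$. Its {\it index\/} is $[\LL:\LL\cap\sigma^{-1}\LL]$.

\begin{lm}\label{loops}
Let $\LL$ be balanced, let $p$ be large, and let $m\le p^{0.58}$. If $\sigma\ne1$ is stable of index at most $m$, then $1-\sigma$ has rank $1$ or $2$. The number of such $\sigma$ is $O(m^{5/2}p^{-1/2})$ in rank $1$ and $O(m^3p^{-1}\log p)$ in rank $2$.
\end{lm}

\begin{proof}
We use Wall's description of isometries by bilinear forms \cite{Wall}. Let $S$ be the intersection of $\LL$ with the image of $1-\sigma$, and let $b$ be its rank. On $S\otimes\Q$ the map $1-\sigma$ has an inverse $\Xi$, and $\Xi+\Xi^*=1$. The pair $(S,\Xi)$ determines $\sigma$.

The $x\in\LL^\vee$ with $(1-\sigma)x\in\LL$ form a subgroup of index at most $2m$, because stability removes the condition at $p$. Since $S$ is primitive, orthogonal projection maps $\LL^\vee$ onto $S^\vee$. It maps this subgroup into $\Xi S$. Hence $[S^\vee:S^\vee\cap\Xi S]\le2m$.

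Let $N$ be the matrix $\big((\Xi s_i,s_j)\big)$ for a basis of $S$, and let $y=[S:S\cap\Xi^{-1}S^\vee]$. Then $yN$ is integral, and the last inequality says that $y\det N\le2m$. The symmetric part of $N$ is half the Gram matrix of $S$. Adding a skew matrix to a positive definite one does not decrease the determinant. Therefore
$$
\det S\le2^b\det N\le2^{b+1}m .
$$
Hermite's inequality gives $\det S\gg p^{b/5}$, so $b\le2$. If $b=1$, then $\sigma$ is the reflection in a vector of length $O(\sqrt m)$, and the first count follows.

If $b=2$, let $\pm t$ be the nondiagonal entries of the skew part of $N$. Then $2yt\in\Z$ and $y(\frac14\det S+t^2)\le2m$. For a given $S$ we thus have $y\le8m/\det S$, with $O(\sqrt{my})$ values of $t$ for each $y$. This leaves $O(m^2(\det S)^{-3/2})$ isometries. A reduced basis of $S$ satisfies $|s_1||s_2|\ll\sqrt{\det S}$. Splitting dyadically by $|s_1|$, we see that there are $O(D^{5/2}p^{-1}\log p)$ lattices $S$ with $\det S\le D$. Summing over dyadic $D\ll m$ gives the second count.
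\end{proof}

Let ${\mathfrak m}\gg p^2$ be the mass of the balanced lattices. For a unit vector $\phi\in{\mathcal M}^\pm$ put
$$
\omega_\phi=\sum_{[\LL]\text{ balanced}}|\SO(\LL)|^{-1}|\phi(\LL)|^2,
$$
so that $0\le\omega_\phi\le1$.

\begin{lm}\label{trace}
Let $\alpha$ be a Dirichlet polynomial of length $Y=p^{0.56}$. For either space ${\mathcal M}^\pm$, the sum over the forms in Theorem~\ref{JL}(1) satisfies
$$
\sum_\phi\omega_\phi\,\alpha(\phi)={\mathfrak m}\,\dim\rho\;\E_\Pl[\alpha]+O(p^{1.9}).
$$
\end{lm}

\begin{proof}
Write $\alpha=\sum c_mm^{-1/2}$. Let $\tau$ and $\tau_m$ be the spherical Hecke functions away from $p$ with Satake transforms $\alpha$ and $c_m$. Then $\tau(1)=\E_\Pl[\alpha]$. The Satake transform is triangular for the dominance order, so $\tau_m(t(a))=0$ unless $m/|a|$ is the square of an integer. The double coset of $t(a)$ has volume at least $a_1^3a_2$, and $\|\tau_m\|_2^2=\E_\Pl|c_m|^2\le p^{o(1)}$. Summing over $m$ gives
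\begin{equation}\label{kernel}
|\tau(t(a))|\le p^{o(1)}a_1^{-2}a_2^{-1}\le p^{o(1)}|a|^{-3/2}.
\end{equation}

Evaluate the kernel of $\tau$ on the diagonal at a lattice $\LL$. Summing over the whole basis of ${\mathcal M}^\pm$, we get
\begin{equation}\label{pretrace}
\sum_\phi\alpha(\phi)|\phi(\LL)|^2=\sum_\gamma\vartheta^\pm(\gamma)\,\tau(t(a_\gamma))\tr\rho(\gamma).
\end{equation}
Here $\gamma$ runs over the elements of $G'(\Q)$ that preserve $\LL\otimes\Z_p$, and $a_\gamma=(a_1,a_2)$ is defined by $\LL/(\LL\cap\gamma^{-1}\LL)\cong\Z/a_1\times\Z/a_2$. Only $|a_\gamma|\le Y$ contributes.

Let $\LL$ be balanced and $\gamma\ne1$. One of $\pm\gamma$ is a stable isometry $\sigma\ne1$ of index $|a_\gamma|$. If $1-\sigma$ has rank one, it embeds $\LL/(\LL\cap\sigma^{-1}\LL)$ in $\Q/\Z$, so $a_2=1$. By Lemma~\ref{loops}, \eqref{kernel} and dyadic summation, the terms $\gamma\ne1$ contribute at most
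$$
p^{o(1)}\big(Y^{1/2}p^{-1/2}+Y^{3/2}p^{-1}\big)\ll p^{-0.1}.
$$
Now sum \eqref{pretrace} over the balanced classes, with weights $|\SO(\LL)|^{-1}$.

It remains to remove the other eigenforms. If the Satake eigenvalues of $\phi$ have modulus at most $q^\nu$, then $|c_m(\phi)|\le p^{o(1)}m^\nu$. So the forms in parts (2) and (3) of Theorem~\ref{JL} contribute at most $p^{o(1)}(pY+Y^2)\ll p^{1.6}$.
\end{proof}

\section{Second Version of Main Result}

To combine Lemma~\ref{trace} with the second moment \eqref{second}, we need to know that the harmonic weights are rarely small. This requires only an upper bound for the adjoint $L$-value.

\begin{lm}\label{weights}
We have $\sum h_\pi^{-2}\ll p^6$, where the sum is over the $\pi\in\F_p$ with $\Pi$ cuspidal.
\end{lm}

\begin{proof}
Normalize $\phi\in\pi^K$ so that $W_\phi|_{G(\R)}$ is a fixed vector of minimal type. Chen and Ichino \cite[Theorem 2.1]{CI} show that $\|\phi\|^2$ is a constant depending only on $\kappa$ times $p^{-1}(1+p^{-2})^{-1}L(1,\pi,\Ad)$. Relative to the hyperspecial normalization, $K_p$ has volume $1/(p^2+1)$ and $U(\Q_p)\cap K_p$ has volume $p$. Thus $m_p\asymp p^{-3}$ and
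$$
h_\pi^{-1}\asymp p^2L(1,\pi,\Ad).
$$
It therefore suffices to prove that $\sum h_\pi L(1,\pi,\Ad)^3\ll1$.

We have $L(s,\pi,\Ad)=L(s,\Pi,\Sym^2)$. The partial $L$-function is holomorphic away from $0$ and $1$ by \cite{Ta}. It is holomorphic at $1$ because $\Pi$ is cuspidal of symplectic type. By temperedness and the functional equation, the completed $L$-function is entire, with all its zeros in $0\le\RE s\le1$. It has order one \cite{GS} and conductor $p^{O(1)}$. The Hadamard product shows that its modulus increases along $[1,\infty)$; compare \cite{Li}. Put $b_q=\tr\Sym^2x_q$, so that $|b_q|\le10$. We obtain
$$
L(1,\pi,\Ad)\ll L\Big(1+\frac1{\log p},\pi,\Ad\Big)\ll\exp\Big(\sum_{q\le p^{1/4}}\frac{b_q}q\Big)\ll(\log p)^{10}.
$$
Split the sum as $S_1+S_2$, where $S_1$ contains the primes $q\le y=(\log p)^{30}$. The function $S_2$ has length $p^{1/2}$, and $\|S_2\|^2\ll1/y$. Theorem~\ref{orth} gives $h\{|S_2|>1\}\ll1/y$. These $\pi$ therefore contribute $O(1)$ to the third moment.

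The other $\pi$ contribute $O(\sum h_\pi e^{3S_1})$. Since $S_1\ll\log\log\log p$ on $X$, the function $e^{3S_1/2}$ differs by $o(1)$ from its Taylor polynomial in $S_1$ of degree $\lceil\log\log p\rceil$. This polynomial has length $p^{o(1)}$. By Theorem~\ref{orth} and $\E[b_q]=0$,
$$
\sum h_\pi e^{3S_1}\ll1+\E[e^{3S_1}]=1+\prod_{q\le y}\big(1+O(q^{-2})\big)\ll1.\qedhere
$$
\end{proof}

\begin{thm}\label{mr2}
Fix $k\ge3$ and a real primitive Dirichlet character $\chi$, possibly trivial. There is a $c>0$ such that, for $r=0$ and $r=1$ and all large primes $p$, at least $cp^2$ nonlift newforms $f\in S_k(K(p))$ satisfy
$$
\operatorname*{ord}_{s=1/2}L(s,f\otimes\chi,{\rm spin})=r .
$$
In particular, a positive proportion of the antisymmetric newforms have analytic rank one, and a positive proportion of the symmetric newforms have analytic rank zero.
\end{thm}

\begin{proof}
Choose the mollifier with $\theta=1/10$ and $I_r>0$. Then $A_rM$ has length $p^{0.56}$. Choose the space ${\mathcal M}^\pm$ whose newforms satisfy $\sgn(\pi\otimes\chi)=(-1)^r$. For these, \eqref{afe} gives $\Lambda^{(r)}(0)=2A_r(\pi)+O(p^{-10})$. Since $0\le\omega_\phi\le1$, Lemmas~\ref{trace} and~\ref{main} give
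$$
\sum_\pi|\Lambda^{(r)}(0)M(\pi)|\gg p^2\ell^r,
$$
where $\pi$ runs over the members of $\F_p$ with $\Pi$ cuspidal. Let $N_r$ be the number of these with $\Lambda^{(r)}(0)\ne0$. By H\"older's inequality, \eqref{second} and Lemma~\ref{weights}, the same sum is at most
$$
N_r^{1/4}\Big(\sum h_\pi^{-2}\Big)^{1/4}\Big(\sum h_\pi\Lambda^{(r)}(0)^2M(\pi)^2\Big)^{1/2}\ll N_r^{1/4}p^{3/2}\ell^r .
$$
Hence $N_r\gg p^2$. The last assertion follows from $\dim S_k(K(p))\ll p^2$.
\end{proof}

\section{Examples}

In weight $3$, every antisymmetric eigenform of prime level is a nonlift newform. These eigenforms give a basis of the canonical forms on a smooth projective model of $K(p)^+\backslash{\mathcal H}_2$, see \cite{GPY}. The Borcherds products of levels $167$, $173$ and $197$ in \cite{GPY} belong to these spaces. Theorem~\ref{mr2} gives the following.

\begin{cor}
For all large primes $p$, the eigenforms of analytic rank one span a subspace of dimension $\gg p^2$, and hence a positive proportion, of the canonical forms on the moduli space of Kummer surfaces with a polarization of type $(1,p)$.
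\end{cor}

For each such eigenform, the Beilinson--Bloch conjecture predicts that the corresponding part of the Chow group of homologically trivial curves has rank exactly one. We do not prove this. On the symmetric side, Sweeting \cite{Sw} has shown under technical hypotheses that analytic rank zero in weight $3$ forces the Bloch--Kato Selmer group to vanish. Theorem~\ref{mr2} supplies the analytic hypothesis for a positive proportion of the forms.

The constants in Theorem~\ref{mr1} are large enough to give simultaneous nonvanishing. The next statement is the analogue of the nonvanishing used with the Gross--Zagier formula.

\begin{cor}
Fix $k\ge3$ and a quadratic field with character $\chi$. For every large inert prime $p$ there are antisymmetric nonlift newforms $f\in S_k(K(p))$ for which $L(s,f,{\rm spin})L(s,f\otimes\chi,{\rm spin})$ has a simple central zero. Their harmonic proportion among the antisymmetric forms is at least $\frac38-o(1)$.
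\end{cor}

\begin{proof}
Since $\chi(p)=-1$, twisting reverses the root number. The sets $\{\rk(\pi)=1\}$ and $\{\rk(\pi\otimes\chi)=0\}$ therefore both lie in $\{\sgn(\pi)=-1\}$. Their intersection has weight at least $\frac7{16}+\frac14-\frac12-o(1)=\frac3{16}-o(1)$. The $\pi$ with $\Pi$ not cuspidal have weight $o(1)$.
\end{proof}

For general $n$, Theorem~\ref{mr1} produces primitive $L$-functions of analytic rank one in every even degree.

\begin{cor}
For each $n$ and $\kappa$ and every large prime $p$, there is a cuspidal representation of $\GL_{2n}(\A)$ of symplectic type, with conductor $p$ and infinitesimal character $(\pm\kappa_1,\dots,\pm\kappa_n)$, whose $L$-function has a simple zero at the center.
\end{cor}

Weight $2$ corresponds to $\kappa=(\frac12,\frac12)$. This infinitesimal character is singular, so the proof of Lemma~\ref{gap} fails, and there are no corresponding algebraic modular forms. Our results therefore say nothing about the ranks of abelian surfaces.

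\end{document}
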